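\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\cJ}{\mathcal{J}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cT}{\mathcal{T}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\de}{\delta}\newcommand{\e}{\varepsilon}\newcommand{\te}{\theta}\newcommand{\vt}{\vartheta}
\newcommand{\ka}{\kappa}\newcommand{\la}{\lambda}\newcommand{\z}{\zeta}\newcommand{\p}{\partial}
\newcommand{\lec}{\lesssim}\newcommand{\gec}{\gtrsim}
\newcommand{\ud}{\underline{d}}\newcommand{\uH}{\underline{H}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
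\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]

\title[Blow-up for non-hyperbolic systems]{Blow-up of real solutions to general non-hyperbolic systems, governed by the Fourier half space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real analytic solutions of quasilinear systems $u_t+A(u)u_x=0$ near a constant state where hyperbolicity fails. The unknown may take values in any Banach space. We assume only that the most unstable eigenvalue is simple, dominant and genuinely nonlinear. Every sufficiently small trigonometric polynomial whose highest mode excites this eigenvalue then leads to blow-up in finite time, and so do all nearby analytic data. The solution stays small in $C^{1/2}$, while its gradient diverges with a universal square root profile. The blow-up time is determined up to an error tending to zero. It is the time at which an explicit global solution on the Fourier half space leaves the tempered distributions. This is a non-hyperbolic counterpart of John's theorem on shock formation. As applications, we obtain finite time singularities from arbitrarily small perturbations of unstable shear flows for the hydrostatic Euler equations, and of two-stream equilibria for the Vlasov--Benney equation.
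\end{abstract}

\tableofcontents

\section{Introduction}
We consider real solutions of the Cauchy problem
\EQ{\label{eq} u_t+A(u)u_x=0,\qquad u(x,0)=u_0(x),}
where $u(x,t)$ is defined for $x\in\T=\R/2\pi\Z$ and takes values in a real Banach space $X$. Here $A$ is a real analytic map from a neighborhood of $0\in X$ to the bounded operators on $X$. The case $X=\R^n$ covers systems of conservation laws and plane waves in higher dimensions. Infinite dimensional $X$ covers kinetic and hydrostatic models. We are interested in the case where $A(0)$ has non-real spectrum.

Nakanishi and Wang \cite{NW} proved that a very general class of evolution equations, hyperbolic or not, is globally wellposed for distributions whose Fourier transform is supported in a half space. Their solutions continue beyond classical blow-up, leaving the tempered distributions. They point out that the main drawback of the theory is that it contains no nontrivial real solution. The goal of this paper is to show that for \eqref{eq} a half space solution nevertheless governs the real solution during its whole life, and determines when and how it blows up.

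For strictly hyperbolic, genuinely nonlinear systems, John \cite{Jo} proved that all small nontrivial compactly supported data blow up. The asymptotic lifespan is in \cite{Ho}. Without hyperbolicity, the general theory has mostly concerned instability and non-existence outside the analytic class, see M\'etivier \cite{Me} and Lerner, Nguyen and Texier \cite{LNT}. The closest general result on analytic solutions known to us is by Albritton and Ogden \cite{AO}. For finite systems without real characteristic speeds, they construct solutions that lose analyticity, by means of an unstable manifold. As in the earlier constructions for vortex sheets \cite{CO2,DR}, the singularity is put in at the final time, so this does not tell what happens to given initial data. For $2\times2$ systems the hodograph transform is available. It yields square root branch points in the complex plane \cite{CEHL} and the elliptic umbilic catastrophe of Dubrovin, Grava and Klein \cite{DGK}. There is no such transform for general larger systems.

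The scenario proved below is modelled on Moore's formal analysis of vortex sheets \cite{Mo}, see also \cite{CO1}. The reduction to frequencies of one sign, and the form of the critical time, are his ideas. The vortex sheet equation is nonlocal and is not treated here.

\subsection{Blow-up results}
We make two assumptions.
\begin{description}
\item[(N-i) Dominant eigenvalue] $A(0)$ has an isolated, algebraically simple eigenvalue $\la_0$ with $\sigma:=-\im\la_0>0$. Apart from $\la_0$ and $\bar\la_0$, the spectrum lies in $\{|\im\mu|<\sigma\}$.
\item[(N-ii) Genuine nonlinearity] If $\la(u)$ is the eigenvalue of $A(u)$ near $\la_0$, and $r_0$ is an eigenvector for $\la_0$, then $\la'(0)r_0\ne0$.
\end{description}
For $X=\R^n$, these hold on an open dense subset of the pairs $(A(0),A'(0))$ with $A(0)$ having a non-real eigenvalue. Linear systems show that (N-ii) cannot simply be dropped. Replacing $(x,t)$ with $(x-t\re\la_0,\sigma t)$ and scaling the right and left eigenvectors $r_0,\ell_0$, we normalize
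\EQ{\la_0=-i,\qquad \la'(0)r_0=-i,\qquad \ell_0r_0=1.}

Fix a real trigonometric polynomial $f=\sum_{|k|\le K}f_ke^{ikx}$ with $K\ge1$ and $a:=\ell_0f_{-K}\neq0$. The half space problem associated with the data $\e f$ is
\EQ{v_t-i(1+v)v_x=0,\qquad v(x,0)=\e ae^{-iKx}.}
It is globally wellposed by \cite[Theorem 1.1]{NW}. The method of characteristics gives
\EQ{\label{v} v=\frac1{Kt}\cT\big(Kt\e ae^{Kt-iKx}\big),\qquad \cT(\z):=\sum_{n\ge1}\frac{n^{n-1}}{n!}\z^n.}
The series $\cT$ has radius of convergence $1/e$. Hence $v(t)$ is continuous for $0\le t\le T$ and is not a tempered distribution for $t>T$, where $T=T(\e)$ is defined by
\EQ{\label{T} \e|a|KTe^{KT+1}=1.}
Thus $KT=\log\frac1\e-\log\log\frac1\e+O(1)$ as $\e\to+0$. Choose $x_0\in\R$ with $e^{iKx_0}=a/|a|$.

\begin{thm}\label{main}
Assume {\rm(N-i)--(N-ii)} and let $f$ be as above. There is $\te_*>0$ with the following property. Let $\e>0$ and $u_0=\e f+g$, where $g$ is real on $\R$, $2\pi$-periodic, of mean zero, and holomorphic for $|\im z|<T+5$. Suppose that
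\[\te:=1/T+T\sup_{|\im z|<T+5}|g(z)|\le\te_*.\]
Then the real analytic solution of \eqref{eq} has a finite maximal time $T^*$, and the following hold, with constants depending only on $A$ and $f$.
\begin{enumerate}
\item $T^*=T+O(\te)$. For $T/2\le t<T^*$, the widest strip $|\im z|<\rho(t)$ on which $u(t)$ is holomorphic has $\rho(t)=(1+O(1/T))(T^*-t)$.
\item For $0\le t<T^*$,
\[\|u(t)\|_{C^{1/2}}\lec 1/T,\qquad \big\|u(t)-2\re\big[v(\min(t,T))r_0\big]\big\|_{L^\infty}\lec\te^{1/2}/T.\]
\item For $T^*-1\le t<T^*$ there is a $2\pi$-periodic set of points
\[z_j=x_0+2\pi j/K+i(T^*-t)+O(\te)\quad(j\in\Z),\qquad \min_j\im z_j=\rho(t),\]
such that for every real $x$ and the point $z_j$ nearest to $x$,
\EQ{\label{profile} Tu_x(x,t)=2\re\frac{-i\,r_0}{\sqrt{2iK(x-z_j)}}+O\big(1+\te|x-z_j|^{-1/2}\big).}
\end{enumerate}
\end{thm}

For $g=0$, the theorem applies to all small $\e$ and gives $T^*=T+O(1/|\log\e|)$. Since $r_0$ and $\bar r_0$ are linearly independent, \eqref{profile} implies
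\EQ{\label{rate} \|u_x(t)\|_{L^\infty}\sim T^{-1}(T^*-t)^{-1/2}\qquad(t\to T^*).}
Integrating \eqref{profile} in $x$ and letting $t\to T^*$, we find a point $x_*$ near which $|u(x,T^*)-u(x_*,T^*)|\sim|x-x_*|^{1/2}/T$. So the exponent $1/2$ is optimal. The blow-up happens while $u$ is still small, so it precedes the time $K^{-1}\log\frac1\e$ at which the linear instability reaches size one.

In the hyperbolic case, a small solution continues after blow-up with shocks. In the elliptic case there is no such continuation.

\begin{cor}\label{noext}
Suppose in addition that $X=\R^n$, $A=F'$ for some flux $F$, and $A(0)$ has no real eigenvalue. There is $c>0$, depending only on $F$, such that $u$ has no extension beyond $T^*$ as a weak solution of $u_t+F(u)_x=0$ with $|u|\le c$.
\end{cor}

Applications to the hydrostatic Euler and Vlasov--Benney equations are stated in Section \ref{s:Ex}. We do not prove stability under perturbations depending on further space variables.

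\subsection{Outline of the paper}
The singularities arrive from the complex plane. It is not enough to compare $u$ with $v$ in a strip, because any loss in the width of the strip stops the argument before $T^*$. We use instead a domain defined by the solution itself, through the Jacobian of the complex characteristic flow. Its boundary has shallow wedges whose vertices follow the singularities, and all characteristics leave it strictly.

In Section \ref{s:wave} we derive the equations for the waves, following John \cite{Jo}, with an integrating factor as in Lax \cite{La}. In Section \ref{s:dom} we define the domain and study its shape. Section \ref{s:est} contains the a priori estimates. In Section \ref{s:bup} we continue the solution until a vertex reaches the real line, and prove the above results. Section \ref{s:Ex} gives the applications.

\subsection{Notations}
The norm of the complexification of $X$, chosen invariant under conjugation, is denoted by $|\cdot|$. We write $z=x+iy$, $\de:=1/T$, and $F'[V]$ for the derivative of $F(u)$ in the direction $V$. Square roots are principal. We will fix constants $\nu,\te_0,M,\te_*$ in this order. The constants in $\lec$, $\sim$ and $O(\cdot)$ are independent of $\te_0$, $M$, $T$ and the parameter $\eta$ below. Dependence on $M$ is shown by a subscript.

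We use the Cauchy--Kovalevskaya theorem for Banach space valued functions \cite{Ni}. Data that are holomorphic and small on a disc of radius $\rho$ have a solution of \eqref{eq} that is holomorphic in $(z,t)$ on the concentric disc of radius $\rho/2$ for $|t|<c\rho$. It is locally unique among solutions that are $C^1$ in $t$ and holomorphic in $z$.

Put $\psi(\xi):=e^{-1-KT}e^{-iK(\xi-x_0)}$. By \eqref{T} and Cauchy's estimates, for $n\le2$,
\EQ{\label{data} &|\p_z^nu_0|\lec\de e^{|y|-T}\qquad(|y|\le T+4),\\ &|\p_z^n(\ell_0u_0-\de\psi/K)|\lec\de\te\qquad(0\le y\le T+4).}

\section{Decomposition into waves}\label{s:wave}
For small complex $u$, choose holomorphic right and left eigenvectors $r(u),\ell(u)$ for $\la(u)$, with $\ell r=1$ and $r(0)=r_0$. Their counterparts for $\bar\la_0$ are $r^*(u):=\overline{r(\bar u)}$, and similarly $\ell^*,\la^*$. Define the spectral projections $P_2:=I-r\ell$ and $P_1:=P_2-r^*\ell^*$. For a solution that is holomorphic in $z$ and real for real $z$, let
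\EQ{V:=u_z,\quad p:=\ell V,\quad p^*:=\ell^*V,\quad W:=P_2V,\quad q:=P_1V.}
Then $V=pr+W$ and $W=p^*r^*+q$. Also $p^*(z)=\overline{p(\bar z)}$ and $q(z)=\overline{q(\bar z)}$.

Let $D:=\p_t+\la\p_z$. On functions that are not holomorphic, $D$ means the derivative along the curves $\dot z=\la$, which we call characteristics. They move downward with speed close to $1$. Let $\Phi$ solve $D\Phi=0$ with $\Phi(z,0)=z$, and put
\EQ{J:=1/\Phi_z,\qquad \p_\xi:=J\p_z,\qquad b:=Jp,\qquad \cJ:=Je^{\mathfrak nu}.}
Here $\mathfrak n:=\la'(0)(A(0)+i)^{-1}P_2(0)$, the inverse being taken on $\ker\ell_0$. We have $DJ=\la_zJ$, so $D$ commutes with $\p_\xi$.

\begin{lem}
There are holomorphic functions $\gamma(u)$, $\Gamma_k(u)$, with values in scalars, linear forms ($k=1,3$) and bilinear forms ($k=2$), such that $\gamma(0)=-i$, $\Gamma_3(0)=0$ and
\EQ{\label{bJ} Db=b\,\Gamma_1W+J\,\Gamma_2(W,W),\qquad D\cJ=\gamma b+\cJ\,\Gamma_3W.}
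Moreover,
\EQ{\label{trans} |q_t+AP_1q_z|+|W_t+AP_2W_z|+|p^*_t+\la^*p^*_z|\lec|V||W|.}
\end{lem}
\begin{proof}
We have $Du=-(A-\la)W$ and $V_t+AV_z=-A'[V]V$. Differentiating $\ell(A-\la)=0$ gives $\ell A'[V]=\la'[V]\ell-\ell'[V](A-\la)$. Hence
\EQ{\label{Dp} Dp+\la_zp=\ell'[V](A-\la)V-\ell'[(A-\la)V]V.}
Since $(A-\la)V=(A-\la)W$ and $JV=br+JW$, this is the equation for $b$. The equation for $\cJ$ holds with $\gamma:=e^{\mathfrak nu}\la'[r]$ and $\Gamma_3:=(\la'-\mathfrak n(A-\la))P_2$.

Each expression in \eqref{trans} is a quadratic form in $V$, so it suffices to check that it vanishes for $V=r$. For $p^*$ this follows from the starred version of \eqref{Dp}. For $P=P_1,P_2$, the form is
\[-PA'[V]V-P'[AV]V+APP'[V]V.\]
Differentiating $Pr=0$ and $(A-\la)r=0$ gives $P'[r]r=-Pr'[r]$ and $PA'[r]r=-(A-\la)Pr'[r]$. So the three terms cancel at $V=r$.
\end{proof}

Let $B_k:=A(0)P_k(0)$. By (N-i), there are $\ka\in(0,1)$ and $R\ge2$ such that the spectrum of $B_k$ lies in the interior of $\Sigma_k$, where
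\EQ{\Sigma_1&:=\{|\re\mu|\le R,\ |\im\mu|\le1-\ka\},\\ \Sigma_2&:=\{|\re\mu|\le R,\ \ka-1\le\im\mu\le2\}.}
Suppose that a bounded operator $B$ has spectrum in the interior of a compact convex set $\Sigma$. If $F_t+BF_z=N$ near the cone $\{(z-\tau\mu,t-\tau)\mid\mu\in\Sigma,\ 0\le\tau\le\tau_0\}$, with $F$ holomorphic in $z$, then
\EQ{\label{Duh} F(z,t)=\oint_{\p\Sigma}(\mu-B)^{-1}\Big[&F(z-\tau_0\mu,t-\tau_0)\\&+\int_0^{\tau_0}N(z-\tau\mu,t-\tau)d\tau\Big]\frac{d\mu}{2\pi i}.}
Indeed, the derivative of the right side in $\tau_0$ vanishes by Cauchy's theorem.

\section{A complex domain attached to the singularities}\label{s:dom}
\subsection{The model domain}
The function $\cT$ is the principal inverse of $we^{-w}$, see \cite{Lam}. It is holomorphic off $[1/e,\infty)$, and
\EQ{\label{tree} 1-\cT(\z/e)=\sqrt{2(1-\z)}+O(|1-\z|)\qquad(\z\to1).}
For small $\nu>0$ and $0\le\vt\le1$, let
\[\phi(\z):=|\z|-\nu|1-\z|,\qquad \cZ:=\{\phi\le1\},\qquad w_\vt(\z):=\vt^{-1}\cT(\vt e^{-\vt}\z),\]
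with $w_0(\z):=\z$. Thus $w_\vt$ inverts $w\mapsto we^{\vt(1-w)}$, and $w_\vt(1)=1$.

\begin{lem}\label{Lambert}
Let $\z\in\cZ$, $w=w_\vt(\z)$ and $j:=1-\vt w$. Uniformly in $\vt$ and small $\nu$,
\begin{gather*}
|w|\sim|\z|,\qquad |j|^2\sim(1-\vt)^2+|1-\z|,\qquad \re j\gec|j|,\\
|1-w|\lec|j|,\qquad \re(1-w)\ge-C\nu|j|.
\end{gather*}
\end{lem}
\begin{proof}
The set $\cZ$ is star-shaped about $0$. On it we have $|\z|\le1+3\nu$ and $\re(1-\z)\ge-\nu|1-\z|$. Let $k:=\vt e^{1-\vt}\in[0,1]$, so that $j=1-\cT(k\z/e)$ and $1-k\sim(1-\vt)^2$. The coefficients of $\cT$ are positive, so $|\cT(\z/e)|<1$ for $|\z|\le1$, $\z\ne1$. Together with \eqref{tree} and compactness, this gives $\re j\gec|j|$ and
\[|j|^2\sim|1-k\z|\sim(1-k)+|1-\z|.\]
The bounds on $|w|$ and $|1-w|$ follow from $w=\z e^{1-\vt-j}$ and $1-w=j-(1-\vt)w$. If $|\z|\le1$, then $|w|\le w_\vt(1)=1$. Otherwise $\z$ is joined to the unit circle by a radial segment of length at most $\nu|1-\z|\lec\nu|j|^2$, on which $|w_\vt'|\lec1/|j|$. Hence $|w|\le1+C\nu|j|$.
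\end{proof}

\subsection{Admissible times}
From now on $\psi$ stands for $\psi(\Phi)$. We expect $\cJ\approx1-\de t\psi$, and would like to define the domain by the values of $1-\cJ$. This degenerates at $t=0$, so we set
\EQ{&\chi(t):=\tfrac18(1-2\de t)_+^2,\qquad \Lambda:=\de t+\chi,\qquad \vt:=\de t/\Lambda,\\ &w:=1-\cJ+\chi\psi,\qquad \z:=we^{\vt(1-w)}.}
For $0\le t\le2T$ we have $1/8\le\Lambda\le2$, $\de/2\le\Lambda'\le\de$ and $0\le\vt'\lec\de$. For $t\ge T/2$ we have $\vt=1$ and $w=1-\cJ$.

Given a positive function $H(x,t)$, we use the depth and the weights
\[d:=H-|y|,\quad \ud:=\min(1,d),\quad \uH:=\min(1,H),\quad E:=e^{-\ka H/4}+e^{-\ka t/4}.\]
Fix $\eta\in(0,1/10)$. It keeps the domain away from the singularities, and will be sent to $0$.

\begin{defn}
A time $t_1\in[0,2T]$ is \emph{admissible} if there is $H\in C^1(\T\times[0,t_1])$ with $H\ge\eta$ such that the following hold. The solution $u$ is analytic near $\{|y|\le H,\ 0\le t\le t_1\}$. The function $\Phi$ is analytic with $\Phi_z\ne0$ near $\cK:=\{0\le y\le H,\ 0\le t\le t_1\}$. On $\cK$:
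\begin{description}
\item[(B0)] $w=w_\vt(\z)$ and $\phi(\z)\le1-\eta$, with equality exactly on the top $y=H$.
\item[(B1)] $|u|\le\de^{1/2}$, $|p|\le M\de\,\ud^{-1/2}$, $|W|\le M\de E\uH^{-1/2}$, and $|W_z|\le M^2\de E\uH^{-1}\ud^{-1/2}$.
\item[(B2)] $|\cJ-1+\de t\psi|+|T\,D\cJ+\psi|+|\p_\xi\cJ-iK\de t\psi|\le\te_0$.
\end{description}
\end{defn}

At $t=0$ we have $J=1$, and $\z=w=\psi/8+O(\de)$ in $C^1$. So (B0) defines a graph with $T-C\le H(x,0)\le T+4$. By \eqref{data} and \eqref{bJ}, (B1) and (B2) hold if $M$ is large and $\te_*$ is small. Hence $0$ is admissible.

\begin{lem}\label{geom}
Let $\nu$ be small, and then $\te_0$ small. For an admissible $t_1$, we have:
\begin{enumerate}
\item $|H_x|\le\ka/(8R)$ and $|H_t+1|\lec\de+\sup|u|$. On the top, $D(y-H)\gec\de|J|\gec\de\eta^{1/2}$.
\item $\ud\lec|J|^2\lec\uH$ on $\cK$.
\item The backward characteristic from any $(z,t)\in\cK$ stays in $\cK$. At time $t-\tau$ it satisfies $\ud\gec|J|\de\tau$.
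\item For $t\ge T/2$, the top has exactly $K$ points $z_j$ per period at which $\z=\z_\eta:=1-\eta/(1+\nu)$. These \emph{vertices} satisfy $\min_j\im z_j=\min_xH+O(\eta)$ and $\dist(x,\{z_j\})\lec H(x,t)$.
\end{enumerate}
\end{lem}
\begin{proof}
By (B2),
\[w=\Lambda\psi+O(\te_0),\quad Dw=\Lambda'\psi+O(\de\te_0),\quad \p_\xi w=-iK\Lambda\psi+O(\te_0).\]
In particular $|\psi|\lec1$. Since $\chi=(1-\vt)\Lambda$ and $1-\vt\lec|j|$, both $\cJ$ and $J$ are equal to $j(1+O(\te_0))$.

In the region $\phi\ge1/2$ we have $|w|\sim1$, and so
\EQ{\label{logz} &\p_z\log\z=-iK(1+O(\te_0)),\\ &D\log\z=\frac{\Lambda'}\Lambda j(1+O(\te_0))+\vt'(1-w).}
The differential of $\phi$ is $\re[(|\z|+O(\nu))\,\mathrm d\log\z]$. By Lemma \ref{Lambert}, if $\te_0\le\nu$ are small, then
\EQ{\label{mono} \phi_y\sim1,\qquad |\phi_x|\lec\nu,\qquad D\phi\sim\de|J|\qquad(\phi\ge1/2),}
with constants independent of $\nu$. On the top, $H_x=-\phi_x/\phi_y$ and $D(y-H)=D\phi/\phi_y$. Also $|J|^2\gec|1-\z|\gec1-\phi\ge\eta$ and $\la=-i+O(|u|)$. This proves (1) for small $\nu$, which is now fixed.

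Let $\Delta:=1-\eta-\phi$. Integrating $\phi_y$ upward gives $\ud\sim\Delta$. Hence $|J|^2\gec\Delta\sim\ud$.

By \eqref{mono}, a backward characteristic cannot leave through the top. If it has $\phi<1/2$ at time $t-\tau$, then $\ud\gec1$ and (3) holds. Otherwise $\phi\ge1/2$ on $[t-\tau,t]$, and $\p_\tau\Delta\gec\de|J|\gec\de\Delta^{1/2}$ there. This gives $|J|\gec\Delta^{1/2}\gec\de\tau$. As $|D\cJ|\lec\de$, it follows that $|J(s)|\gec|J(t-\tau)|$ for $t-\tau\le s\le t-\tau/2$. Integrating $\p_\tau\Delta\gec\de|J|$ over this interval proves (3).

For $t\le T/2$ we have $H\ge1$ by (1), so (2) is clear. Let $t\ge T/2$, so that $|J|^2\sim|1-\z|$. By \eqref{logz}, $\z$ winds monotonically $-K$ times around $0$ along one period of the top. This gives the $K$ vertices. Each point $z$ of the top is joined along the top to a vertex $z_j$, in such a way that
\[\log(\z/\z_\eta)=-iK(z-z_j)(1+O(\te_0)),\qquad|\arg\z|\le\pi.\]
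Hence $|z-z_j|\sim|\z-\z_\eta|$. On the top we also have
\[|\z|-\z_\eta=\nu(|1-\z|-|1-\z_\eta|)\ge\nu\max(0,|\z-\z_\eta|-2\eta).\]
Taking real parts, with $\te_0\ll\nu$, we get
\[H(x,t)\ge\im z_j+c|\z-\z_\eta|-C\eta.\]
Applied at a lowest point, this gives the formula for $\min_j\im z_j$. Since $H\ge\eta$, it also gives $|z-z_j|+|1-\z|\lec H$ on the top. Below the top, either $\phi<1/2$ and $H\gec1$, or vertical integration of \eqref{logz} gives $|1-\z|\lec H$. This proves (2) and (4).
\end{proof}

We record two consequences of (1). First, along the segments $(z-\tau\mu,t-\tau)$,
\EQ{\label{cone} \p_\tau H\ge\tfrac12,\qquad \p_\tau(H-y)\ge\tfrac\ka2\ \ (\mu\in\Sigma_2),\qquad \p_\tau d\ge\tfrac\ka2\ \ (\mu\in\Sigma_1).}
Second, along a backward characteristic from time $t$, with $s=t-\tau$, we have $H\ge\tau/2$, and so
\EQ{\label{intE} \int_0^tE^{1/2}\min(1,\tau)^{-3/4}ds\lec1,\qquad \uH\gec\min(1,\tau).}
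The same holds along the lines of constant $x$.

\section{A priori estimates}\label{s:est}
Let $t_1$ be admissible. We improve (B1) and (B2), uniformly in $\eta$.

\begin{lem}\label{depth}
For $|y|<H$, we have $|V|\lec M\de\,\ud^{-1/2}e^{-d}$ and $|u|\lec M\de e^{-d}$.
\end{lem}
\begin{proof}
By (B1) and symmetry, $|V|\lec M\de\,\ud^{-1/2}$. Let $\rho:=\min_xH$, so that $H-\rho\lec1$. Since $V$ has mean zero, its Fourier series gives $|V|\lec M\de e^{|y|-\rho}$ for $|y|\le\rho-2$. This proves the first bound. Integrating $|u_t|\lec|V|$ in time gives $|u|\lec M\de e^{-H}$ on the real line. Vertical integration then gives the second bound.
\end{proof}

\begin{lem}\label{char}
On $\cK$ we have $|b+i\de\psi|\le C\de\te+C_M\de^2$, and the left side of {\rm(B2)} is at most $C\te+C_M\de$. In particular, $|p|\lec\de\,\ud^{-1/2}$.
\end{lem}
\begin{proof}
Follow the backward characteristic from a point of $\cK$ at time $t$, and write $s=t-\tau$. Let $b_0$ and $b_0'$ be the initial values of $b$ and $b_\xi$ on it. By \eqref{data},
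\[b_0=-i\de\psi+O(\de\te),\qquad b_0'=-K\de\psi+O(\de\te).\]
By (B1), Lemma \ref{geom}(2) and \eqref{intE},
\[|JW|\lec_M\de,\qquad \int_0^t|W|ds\lec_M\de.\]
Gronwall's inequality for \eqref{bJ} gives $b=b_0+O_M(\de^2)$. Since $|u|\lec_M\de$, we obtain $D\cJ=-ib_0+O_M(\de^2)$. Also $\cJ=1+O(\de)$ at $s=0$, and $t\le2T$. This bounds the first two terms of (B2). The bound on $p=b/J$ follows from Lemma \ref{geom}(2).

For the third term, note that $u_\xi=br+JW=O_M(\de)$, so $|J_\xi|\lec_M1$ by (B2). By (B1) and Lemma \ref{geom}(2)--(3),
\[|W_\xi|\lec_M|J|\de E\uH^{-1}(|J|\de\tau)^{-1/2}\lec\omega:=\de^{1/2}E\uH^{-3/4}\tau^{-1/2}.\]
Applying $\p_\xi$ to \eqref{bJ} gives
\begin{align*}
&|Db_\xi|\lec_M|W||b_\xi|+\de\omega+\de^2E\uH^{-1},\\
&|D\cJ_\xi-\gamma b_\xi|\lec_M\de^2+\de|W|+\de\uH^{1/2}\omega.
\end{align*}
The forcing terms in the first line need not be uniformly integrable near $\tau=0$, but they are integrated twice. Gronwall's inequality, Fubini's theorem and \eqref{intE} yield
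\[\int_0^t|b_\xi-b_0'|ds\lec_M\de+\int_0^t\tau\big(\de\omega+\de^2E\uH^{-1}\big)ds\lec\de+\de^{3/2}T^{1/2}+\de^2T\lec\de.\]
The right side of the second line has integral $O_M(\de)$, again by \eqref{intE}. Since $\gamma=-i+O_M(\de)$ and $\cJ_\xi=O(\de)$ at $s=0$, we conclude that $\cJ_\xi=-itb_0'+O_M(\de)$.
\end{proof}

\begin{lem}\label{transv}
On $\cK$ we have
\begin{gather}
|q|\le C\de e^{-d-\ka t/2}+C_M\de^2E\uH^{-1/2},\label{q}\\
|W|\lec M^{1/2}\de E\uH^{-1/2},\qquad |W_z|\lec M\de E\uH^{-1}\ud^{-1/2}.\notag
\end{gather}
\end{lem}
\begin{proof}
Let $N_1:=q_t+B_1q_z$ and $N_2:=W_t+B_2W_z$. Since $q=P_1W$, it follows from \eqref{trans}, (B1) and Lemma \ref{depth} that, on $\cK$,
\EQ{\label{N} |N_1|+|N_2|+|p^*_t+\la^*p^*_z|&\lec|u||W_z|+|V||W|\\&\lec_M\de^2E\uH^{-1}\ud^{-1/2}e^{-d}.}
The bound on $N_1$ holds also for $y<0$ by symmetry.

Consider a backward path along which $H$ grows at rate at least $1/2$ and $d$ at rate at least $\ka/2$. In time $\tau$, the weight $E$ grows at most by the factor $e^{\ka\tau/4}$. So the integral of the right side of \eqref{N} along the path is bounded by
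\EQ{\label{path} \de^2E\int_0^\infty\frac{e^{-\ka\tau/4}\,d\tau}{\min(1,H+\tau)\min(1,\tau)^{1/2}}\lec\de^2E\uH^{-1/2},}
where $E$ and $H$ are taken at the starting point. Now \eqref{q} follows from \eqref{Duh} with $\Sigma_1$ and $\tau_0=t$, together with \eqref{cone} and \eqref{data}.

For $p^*$, follow $\dot z=\la^*$ backward until $y=0$ or $t=0$. This curve descends with speed close to $1$, so \eqref{path} applies. If it ends at time $0$, the value there is $O(\de e^{-t})$ by \eqref{data}. If it ends on the real line, then $|p^*|=|p|$ there. The geometric mean of the bounds in Lemmas \ref{depth} and \ref{char} gives $|p|\lec M^{1/2}\de\uH^{-1/2}e^{-H/2}$, and $H$ is larger there than at the starting point. With \eqref{q}, this proves the bound on $W=p^*r^*+q$.

It remains to estimate $W_z$. By Lemma \ref{depth}, the bound $|W|\lec M\de E\uH^{-1/2}$ holds also for $-\uH/2\le y\le0$. So Cauchy's estimate gives
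\EQ{\label{inner} |W_z|\lec M\de E\uH^{-3/2}\qquad\text{if }y\ge0\text{ and }d\gec\uH.}
This settles the case $y\le H/2$. For $y>H/2$, differentiate \eqref{Duh} for $W$ in $z$, with $\Sigma_2$ and $\tau_0:=\min(t,\uH/(100R))$. On this cone $y\ge H/4$, the weights $E$ and $\uH$ change by bounded factors, and the depth is at least $d+\ka\tau/2$. The term at $\tau_0$ is bounded by \eqref{inner}, or by \eqref{data} if $\tau_0=t$. By \eqref{N} and Cauchy's estimate, the integral term is bounded by
\[C_M\de^2E\uH^{-1}\int_0^{\tau_0}(\ud+\tau)^{-3/2}d\tau\lec_M\de^2E\uH^{-1}\ud^{-1/2}.\qedhere\]
\end{proof}

Now fix $M$ large, and then $\te_*$ small. The three lemmas show that (B1) and (B2) hold with their right sides halved. From now on the constants may depend on $M$. In particular, $\te_0$ may be replaced with $C\te$ in (B2) and \eqref{logz}, and $H_t=-1+O(\de)$.

\section{Blow-up of real solutions}\label{s:bup}
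\subsection{Continuation}
The next lemma uses a version of Zerner's principle \cite{Ze} on extension across a non-characteristic boundary. We include the proof.

\begin{lem}\label{cont}
There is an admissible time $T_\eta$ with $\min_xH(x,T_\eta)=\eta$.
\end{lem}
\begin{proof}
Let $t_1$ be admissible with $\min_xH(x,t_1)>\eta$. Then $t_1<2T$ by Lemma \ref{geom}(1). The Cauchy--Kovalevskaya theorem extends $u$ and $\Phi$ a little in time. Since $\phi_y>0$ on the top, the implicit function theorem extends $H$ with (B0). The improved forms of (B1) and (B2) persist by continuity. So slightly larger times are admissible. It remains to show that the supremum $t_*$ of the admissible times is admissible.

The function $H$ is Lipschitz up to $t_*$, and $|u_z|+|u_t|\lec\ud^{-1/2}$. Hence $u$ is continuous on the closed domain. It extends analytically near the interior points at time $t_*$. Let $z_*$ be a point of the top at time $t_*$, and $u_*$ the value of $u$ there.

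Along $(z_*-\tau\mu,t_*-\tau)$, the depth has derivative $-H_t-H_x\re\mu+\im\mu$, which is affine in $\mu$. For $\mu\in\Sigma_2$ it is at least $\ka/2$. For $\mu$ near $\la(u_*)$ and small $\tau$, it is at least $c\de\eta^{1/2}$, by Lemma \ref{geom}(1) and the continuity of $u$. Hence there are $k>0$ and a compact convex set $\Sigma$, with the spectrum of $A(u_*)$ in its interior, such that $d\ge8k\tau$ on all these segments for $\mu\in\Sigma$ and small $\tau$.

For small $h>0$ and $t_*-h\le t<t_*$, put
\[\mathfrak d(z,t):=k(h+t_*-t)-\dist\big(z,z_*-(t_*-t)\Sigma\big).\]
By convexity, $\mathfrak d$ grows at rate at least $k$ along each backward segment with velocity in $\Sigma$. At time $t_*-h$, the set $\{\mathfrak d>0\}$ has depth at least $4kh$. So $|u-u_*|+h|u_z|=o(1)$ on it as $h\to0$.

We solve \eqref{eq} on $\{\mathfrak d>0\}$ with these data, using \eqref{Duh} with $B=A(u_*)$ and $N=(A(u_*)-A(u))u_z$, in the norm
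\[\|F\|:=\sup|F|+\sup(h\mathfrak d)^{1/2}|F_z|.\]
If $|N|\le(h\mathfrak d)^{-1/2}$, then $|N_z|\lec h^{-1/2}\mathfrak d^{-3/2}$ by Cauchy's estimate. So the integral term of \eqref{Duh} has norm bounded independently of $h$. Since $N$ is quadratic in $u-u_*$, we obtain a contraction on a small ball about $u_*$ when $h$ is small.

The fixed point agrees with $u$ near $z_*-(t_*-t)\Sigma$, by local uniqueness and the identity theorem. It is bounded and holomorphic on a fixed disc about $z_*$ for $t$ near $t_*$. The Cauchy--Kovalevskaya theorem now extends $u$ to a neighborhood of $(z_*,t_*)$.

By compactness and reflection, $u$ is analytic near the closed domain. The characteristic flow extends $\Phi$, with $\Phi_z\neq0$. The bounds (B1) and (B2) pass to the limit. So does (B0), because $\ud\sim1-\eta-\phi$. Finally, $H$ is $C^1$ by the implicit function theorem.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
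All the estimates below are uniform in $\eta$. Let $\rho_\eta(t):=\min_xH(x,t)$. Then $T/2<T_\eta\le2T$, $T_\eta<T^*$, and
\EQ{\label{rho} \rho_\eta(t)=\eta+(1+O(\de))(T_\eta-t).}
At a vertex we have $|J|^2\sim\eta$ and $|b|\sim\de$, and so
\EQ{\label{big} |u_z(z_j,t)|\gec\de\eta^{-1/2}.}
At time $T_\eta$, some vertex has height $O(\eta)$. Thus $T_\eta$ cannot accumulate, as $\eta\to0$, at a time before $T^*$. Hence $T_\eta\to T^*<\infty$. For fixed $t\ge T/2$, \eqref{big} and Lemma \ref{geom}(4) show in the same way that $\rho_\eta(t)\to\rho(t)$. So \eqref{rho} gives the formula for $\rho(t)$.

Next we locate the vertices. Since $Du=-(A-\la)W$ and $\ell(A-\la)=0$, we have $|D\ell_0u|\lec|u||W|$. By \eqref{data} and \eqref{intE},
\EQ{\label{l0} \ell_0u=\de\psi/K+O(\de\te)\quad\text{on }\cK.}
The remainder $u^\perp:=P_2(0)u$ satisfies $|u^\perp_z|\lec|W|+|u||V|$. The geometric mean of (B1) and Lemma \ref{depth} gives $|W|\lec\de E^{1/2}\ud^{-1/2}e^{-d/2}$. Integrating upward from the real line, we get $|u^\perp|\lec\de E^{1/2}+\de^2$. Therefore
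\[\la=-i-i\de\psi/K+O(\de\te+\de E^{1/2}).\]
Integration along the characteristic yields
\[z=\Phi-it-i\de t\psi/K+O(\te).\]
For $t\ge T/2$ we have $w=\de t\psi+O(\te)$ and $\z=we^{1-w}$. Inserting the definition of $\psi$, we obtain
\EQ{\label{zeta} \z=\de t\,e^{-K(T-t)}e^{-iK(z-x_0)}(1+O(\te))+O(\te).}
At the vertices $\z=1+O(\eta)$, and consecutive ones are about $2\pi/K$ apart by \eqref{logz}. So, after renumbering,
\[z_j=x_0+2\pi j/K+i(T-t)+\tfrac iK\log(T/t)+O(\te+\eta).\]
Taking $t=T_\eta$ gives $T_\eta=T+O(\te+\eta)$. This proves (1).

On the real line $|u|\lec\de$ and $|u_x|\lec\de\uH^{-1/2}$. For $t\le T/2$ we have $\uH=1$, and for $t\ge T/2$ we have $\uH\gec\min(1,\dist(x,\{z_j\}))$. This gives the $C^{1/2}$ bound.

For $t\le T/2$, both $u$ and $v$ are $O(\de e^{-T/4})$ on the real line. Let $t\ge T/2$. On the real line $d+\ka t/2\gec T$, so \eqref{q} gives
\EQ{\label{qreal} |q|\lec\de^2E\uH^{-1/2}+\de e^{-cT}.}
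Since $|\p_tP_1(0)u|\lec|q|+|u||V|$, integration in time gives $P_1(0)u=O(\de^2)$. Together with \eqref{l0}, this yields
\[u=\frac2{Kt}\re\big[\cT(\z/e)\,r_0\big]+O(\de\te).\]
The function $\cT(\cdot/e)$ is H\"older continuous of order $1/2$ on $\cZ$, which contains the closed unit disc. Comparing \eqref{zeta} with \eqref{v} proves (2).

Finally let $T^*-1\le t<T^*$, so that $\de t=1+O(\de)$. At real points whose distance from the vertices is at least a small constant, we have $|u_x|\lec\de$, and there is nothing to prove. Otherwise, integrate \eqref{logz} from the nearest vertex, first along the top and then vertically down to $x$. This gives
\[1-\z=iK(x-z_j)\big(1+O(\te+|x-z_j|)\big)+O(\eta).\]
By \eqref{tree}, $\cJ=1-w=\sqrt{2(1-\z)}+O(|1-\z|)$. By Lemma \ref{char} and $\psi=1-\cJ+O(\te)$,
\[Tp=Tb/J=-i\,\cJ^{-1}(1+O(\te))+O(1).\]
On the real line, $u_x=2\re(pr)+q$ with $r=r_0+O(\de)$, and $q$ satisfies \eqref{qreal}. Let $\eta\to0$ along a sequence for which the vertices converge. Their limits satisfy (3). \qed

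\subsection{Proof of Corollary \ref{noext}}
Suppose that such an extension exists. Let $G$ be a difference quotient of $u$ in $x$. Then $G=\tilde u_x$, where $\tilde u$ is an average of translates of $u$. Also $G_t+A(0)G_x=(SG)_x$ for a matrix function $S$ with $|S|\lec c$. For a smooth cut-off $\varphi(t)$ equal to $1$ near $T^*$,
\[(\p_t+A(0)\p_x)(\varphi G)=\p_x(S\varphi G+\varphi'\tilde u).\]
The operator $(\p_t+A(0)\p_x)^{-1}\p_x$ is bounded on $L^4(\T\times\R)$ by the Mikhlin theorem, because $A(0)$ has no real eigenvalue. For small $c$, we obtain a uniform bound on $\varphi G$ in $L^4$, so $\varphi u_x\in L^4$. But \eqref{profile} gives $\|u_x(t)\|_{L^4}^4\gec T^{-4}(T^*-t)^{-1}$ as $t\to T^*$, which is not integrable. \qed

\section{Examples of the equations}\label{s:Ex}
In this section we use the original time variable. Both examples reduce to the multi-stream system of Zakharov \cite{Za},
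\EQ{\label{ms} h_t+(hu)_x=0,\qquad u_t+uu_x+P_x=0.}
Here $h$ and $u$ depend on an additional label $\alpha$ in a compact interval, and $P$ is a functional of $(h,u)$. We take $X=(C^k)^2$ in the variable $\alpha$, for any $k\ge2$, and perturb a state $(1,U(\alpha))$.

The operator $A$ is a rank one perturbation of $A^0(\dot h,\dot u):=(u\dot h+h\dot u,u\dot u)$, whose spectrum is the range of $u$. By \cite[Chapter IV, \S6]{Ka}, the rest of the spectrum consists of the zeros of
\[\mathcal D(c):=1+P'(A^0-c)^{-1}(0,1),\]
with the same multiplicities. Right and left eigenvectors are
\[r=\big(h(u-c)^{-2},-(u-c)^{-1}\big),\qquad P'(A^0-c)^{-1},\]
and $P'r=1$. The last identity and \eqref{profile} show that $P_x$ blows up at the rate \eqref{rate}.

For a measure $m$ on the labels, let $F(c):=\int h(u-c)^{-2}dm$. Its derivative in the direction $r$, with $c$ fixed, is
\EQ{\label{gnl} 3\int h(u-c)^{-4}dm=\tfrac12F''(c).}

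\subsection{Hydrostatic Euler equations}
Consider, on $\T\times[0,1]$,
\EQ{\label{HE} &u_t+uu_x+vu_y+P_x=0,\qquad u_x+v_y=0,\\ &P_y=0,\qquad v|_{y=0,1}=0.}
Illposedness near unstable shear flows is due to Renardy \cite{Re} and Han-Kwan and Nguyen \cite{HN}. Blow-up is known for classes of data with a symmetry or a special structure along a vertical line \cite{CINT,Wo,CIL}. The next result produces singularities from the shear instability itself.

\begin{cor}
Let $U\in C^k([0,1])$ and $F(c)=\int_0^1(U-c)^{-2}dy$. Suppose that $F$ has a unique zero $c$ of least imaginary part $-\sigma<0$, and that $F'(c)F''(c)\ne0$. Let $g\in C^k([0,1])$ be real, with $\int g\,dy=0$ and $\int g(U-c)^{-2}dy\ne0$. For small $\e>0$, \eqref{HE} with the initial velocity $u=U(y)+\e g(y)\cos x$ has a classical solution on $[0,T^*)$, where
\EQ{\label{app1} \sigma T^*=\log\tfrac1\e-\log\log\tfrac1\e+O(1).}
It satisfies $|u-U|\lec1/T^*$, and
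\EQ{\label{app2} \|P_x(t)\|_{L^\infty}\sim(T^*)^{-1}(T^*-t)^{-1/2}\qquad(t\to T^*).}
\end{cor}
\begin{proof}
Use \eqref{ms} with $dm=d\alpha$ on $[0,1]$ and $P=-\int hu^2d\alpha$. A direct computation gives $\mathcal D=1-\int h\,d\alpha+c^2F$. So (N-i) holds. The derivative of $\int h\,d\alpha$ in the direction $r$ is $F(c)=0$. Hence \eqref{gnl} gives $\la'[r]=-F''(c)/(2F'(c))\ne0$. The left eigenvector takes the value $c^2\int g(U-c)^{-2}d\alpha\neq0$ on $(0,g)$. So Theorem \ref{main} applies.

The moments $m_0=\int h\,d\alpha$ and $m_1=\int hu\,d\alpha$ satisfy $\p_tm_0+\p_xm_1=0$ and $\p_tm_1=(1-m_0)P_x$. Initially $m_0=1$ and $m_1$ is constant, so $m_0\equiv1$ by uniqueness of analytic solutions. Since $h-1$ stays small in $C^k$, the map $\alpha\mapsto y=Y:=\int_0^\alpha h$ is a diffeomorphism of $[0,1]$, within $O(1/T^*)$ of the identity. With $v:=Y_t+uY_x$, it transforms \eqref{ms} into \eqref{HE}.
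\end{proof}

The assumptions on $U$ hold for $U=\tanh(L(y-1/2))$ with large $L$. Indeed, as $L\to\infty$, $c^2F$ converges to $c^2(1+c^2)/(1-c^2)^2$, uniformly on $|\im c|\ge1/2$. The limit of $F$ has the simple zeros $\pm i$, where its second derivative is $-3/2$. The claim follows from Hurwitz's theorem.

\subsection{Vlasov--Benney equation}
Consider
\EQ{\label{VB} f_t+vf_x-P_xf_v=0,\qquad P=\int f\,dv.}
This is a quasineutral limit of the Vlasov--Poisson system for ions. Its illposedness near unstable equilibria is studied in \cite{BN,HN,Ba}.

\begin{cor}
Let $m$ be a compactly supported probability measure on $\R$, and $F(c)=\int(v-c)^{-2}dm(v)$. Suppose that $F(c)=1$ has a unique root $c$ of least imaginary part $-\sigma<0$, and that $F'(c)F''(c)\ne0$. For small $\e>0$, \eqref{VB} with the initial data $(1+\e\cos x)\,m$ has a solution on $[0,T^*)$ whose density $P$ is analytic and satisfies $|P-1|\lec1/T^*$, \eqref{app1} and \eqref{app2}. The solution is classical if $m$ has a $C^1$ density.
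\end{cor}
\begin{proof}
Use \eqref{ms} with $U(\alpha)=\alpha$ and $P=\int h\,dm$. Then $\mathcal D=1-F$, so (N-i) holds, and \eqref{gnl} gives (N-ii). The left eigenvector takes the value $\int(\alpha-c)^{-1}dm$ on $(1,0)$, and its imaginary part is not zero. So Theorem \ref{main} applies. The push-forward $f$ of $h\,dm$ by $\alpha\mapsto u(x,t,\alpha)$ solves \eqref{VB}. This map stays close to the identity in $C^k$, which gives the last assertion.
\end{proof}

For two cold beams $m=\frac12(\de_\beta+\de_{-\beta})$ with small $\beta>0$, the only non-real roots are $\pm i\sigma$. They are simple, and $\sigma/\beta\to1$ as $\beta\to0$. Hence $F''(-i\sigma)=6\re(\beta+i\sigma)^{-4}\ne0$ for small $\beta$. By Hurwitz's theorem, the assumptions also hold for all sufficiently narrow smooth approximations of these beams.

\end{document}
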